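# Simple 2-fusion systems of bounded rank and the systems of Solomon and Benson

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each odd prime power $q$, Levi and Oliver constructed an exotic fusion system $\mathcal F_{\rm Sol}(q)$ over a Sylow 2-subgroup of $\mathrm{Spin}_7(q)$. Solomon conjectured that there are no other simple exotic 2-fusion systems. We prove this up to finitely many exceptions in each rank: a simple 2-fusion system whose order is large compared with its rank is either of Lie type in odd characteristic or one of the $\mathcal F_{\rm Sol}(q)$. We also show that $\mathcal F_{\rm Sol}(q)$ is the only saturated fusion system over its 2-group with one class of involutions.

---

While studying groups with the Sylow 2-subgroup of $Co_3$, Solomon [So] met a pattern of 2-fusion which occurs in no finite group. Benson [Be] related this pattern to the Dwyer–Wilkerson space $BDI(4)$. Levi and Oliver [LO, Theorem 2.1] then realized it algebraically. For each odd prime power $q$, they constructed a saturated fusion system $\mathcal F=\mathcal F_{\rm Sol}(q)$ over $S\in\mathrm{Syl}_2(\mathrm{Spin}_7(q))$ such that

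- **(a)** $C_{\mathcal F}(z)=\mathcal F_S(\mathrm{Spin}_7(q))$, where $z$ is the central involution;
- **(b)** all involutions of $S$ are $\mathcal F$-conjugate.

These systems are *simple*: they have no proper nontrivial normal subsystems. They are also *exotic*: they are not the fusion systems of finite groups. Solomon conjectured that no other 2-fusion system has both properties (see [HL]).

The conjecture is known for 2-groups of sectional rank at most four, by Oliver [O]. It has been checked by computer for groups of order at most $2^9$ by Andersen, Oliver and Ventura [AOV], and for order $2^{10}$ by Burrell, Gautam, Lynd and van Beek [BGLB]. The results of Aschbacher [A1, A2] and of Henke and Lynd [HL] apply in all ranks, but they assume that certain subgroups or components of centralizers are given.

Our main result is a converse to the theorem of Levi and Oliver which applies in every rank and assumes nothing about centralizers. Recall that a 2-group has *sectional rank* at most $\ell$ if each of its subgroups is generated by $\ell$ elements.

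**Theorem A.** *For each $\ell$ there is a number $f(\ell)$ with the following property. Let $\mathcal F$ be a simple saturated fusion system over a 2-group of sectional rank at most $\ell$ and order greater than $f(\ell)$. Then $\mathcal F$ is isomorphic either to the 2-fusion system of a finite simple group of Lie type in odd characteristic, or to $\mathcal F_{\rm Sol}(q)$ for some $q$.*

*In particular, apart from the $\mathcal F_{\rm Sol}(q)$, there are only finitely many simple exotic 2-fusion systems of any given sectional rank.*

By [Ma], it is equivalent to bound the rank of the elementary abelian subgroups. Our second result sharpens the existence theorem of Levi and Oliver for each individual $q$: condition (b) implies (a) up to isomorphism, and determines the system.

**Theorem B.** *Let $q$ be an odd prime power and $S\in\mathrm{Syl}_2(\mathrm{Spin}_7(q))$. Every saturated fusion system over $S$ in which all involutions are conjugate is isomorphic to $\mathcal F_{\rm Sol}(q)$.*

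The new case of Theorem B is $q\equiv\pm1\pmod 8$. Otherwise $|S|=2^{10}$, and we deduce it from [BGLB], which is used nowhere else. The proof of Theorem A gives no explicit value for $f(\ell)$ and does not exclude the finitely many exceptions. So Solomon's conjecture itself remains open.

To prove Theorem A, we take an ultraproduct of counterexamples and find in it a maximal torus and a finite 2-adic reflection group. If this group has a suitable root, we construct a quaternion fusion packet and apply Aschbacher's classification [A1]. Otherwise the group has a factor of order two or a factor $G_{24}$, and these lead to $PSL_2(q)$ and to $\mathcal F_{\rm Sol}(q)$. The asymptotic viewpoint is that of Larsen and Pink [LP]. Our tori and roots are modelled on those of $p$-compact groups (see [AG]) and $p$-local compact groups [BLO], whose rank one case was studied by González [Go].

Sections 1 and 2 construct the torus and the roots, and Section 3 the packet. Section 4 concerns finite systems only; it contains a recognition criterion for $\mathcal F_{\rm Sol}(q)$ and the proof of Theorem B. Theorem A is proved in Section 5. The quoted facts (F1)–(F6) about fusion systems are stated in an appendix. Our terminology is that of [AKO].

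## 1. The maximal torus of an ultraproduct

Fix a nonprincipal ultrafilter on $\mathbb N$. A *limit system* is an ultraproduct $\mathcal F$ of saturated fusion systems over finite 2-groups of bounded sectional rank. We write $S$ for the ultraproduct of these groups, and fix such a pair throughout Sections 1–3.

A subset of $S$ is *internal* if it is an ultraproduct of subsets; all finite subsets are internal. The objects of $\mathcal F$ are the internal subgroups. By Łoś's theorem, results on finite groups and fusion systems apply to internal objects, provided that terms such as "cyclic", "of odd order", "generated by" and "simple" are read in almost every factor. The word "finite" keeps its usual meaning.

A morphism is *defined on* an arbitrary subgroup $Y$ if its domain contains $Y$. We write $\sim$ for $\mathcal F$-conjugacy, and "quaternion" includes generalized quaternion. A *torus* is a group isomorphic to $(\mathbb Z/2^\infty)^d$ for some $d\geq0$.

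**Lemma 1.1.** *There is a torus $T\le S$ which contains every torus in $S$. If $S$ is infinite, then $T\ne1$.*

*Proof.* By [DDMS, Chapter 2], $S$ has a powerful internal normal subgroup $G$ of finite index, each subgroup $G^{2^k}$ consists of $2^k$-th powers, and internal subgroups of finite exponent are finite. By [FA, Theorem 1], $\Omega_j(G^2)$ has exponent at most $2^j$, so it is finite.

Let $T$ be the set of elements of finite order in $\bigcap_kG^{2^k}$. It is the union of the finite normal subgroups $T\cap\Omega_j(G^2)$. Its elements are $2^k$-th powers for all $k$, so they centralize these subgroups, and $T$ is abelian. An element of $T$ has a square root in each $G^{2^k}$ ($k\ge1$). All these roots lie in one finite group, so one of them lies in $T$. Thus $T$ is a torus, and it clearly contains all others.

If $S$ is infinite, it contains an infinite internal cyclic group, whose torsion subgroup is $\mathbb Z/2^\infty$. ∎

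Identify $T=(\Lambda\otimes\mathbb Q_2)/\Lambda$ for a $\mathbb Z_2$-lattice $\Lambda$. The *Weyl group* $W\le GL(\Lambda)$ consists of the automorphisms of $T$ whose restriction to each $\Omega_k(T)$ lies in $\mathcal F$. It is compact. A morphism sends each torus in its domain into $T$, and if it is defined on $T$, it induces an element of $W$.

Suppose $y\in S$ acts on $T$ with order two. Let $T^+(y)$ be the largest subtorus centralized by $y$, and set $T^-(y)=[T,y]$. Then
$$T=T^+(y)\,T^-(y),\qquad C_T(y)=T^+(y)\,\Omega_1(T^-(y)),$$
and all elements of $yT^-(y)$ are $T$-conjugate. We say that $y$ *induces a reflection* if $T^-(y)$ has rank one.

An element or subgroup of $S$ is *toral* if some morphism sends it into $T$.

**Lemma 1.2.**

- (a) *If $Y$ is finite and toral, then some morphism defined on $N_S(Y)$ sends $Y$ into $T$.*
- (b) *If $Y$ is toral and centralizes a torus $T'$, then $YT'$ is toral.*
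- (c) *Every morphism between subgroups of $T$ is the restriction of an element of $W$.*
- (d) *A toral element which centralizes $T$ lies in $T$.*

*Proof.* Let $Y'$ be a fully normalized conjugate of a finite subgroup $Y''\le T$. Every $\mathcal F$-isomorphism $Y''\to Y'$ extends to $C_S(Y'')\ge T$, so $Y'\le T$. With (F1), this proves (a). It also proves (c) for finite subgroups, and the general case follows by compactness.

For (b), write $Y$ as the product of a torus and a finite group, and apply (a) to the finite group. In (d), part (a) gives a morphism $\varphi$ with $\varphi(\langle y\rangle T)=T=\varphi(T)$. ∎

The next criterion reduces questions about strong closure to elements whose squares lie in $T$.

**Lemma 1.3.** *Let $T'\le T$ be a $W$-invariant subtorus, and let $N\trianglelefteq S$ be internal. Assume that*

- (i) *$N$ contains each $y$ which is conjugate to an element of $T'$ and satisfies $y^2\in T'$;*
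- (ii) *$\varphi(P\cap N)\le N$ for each morphism $\varphi\colon P\to S$ with $T'\le P$.*

*Then $N$ is strongly closed.*

*Proof.* Suppose not. Choose $Q$ of maximal order on which some morphism carries an element of $Q\cap N$ out of $N$. By (F1) and (ii), we may assume that $Q$ is essential, that $T'\not\le Q$, and that the stabilizer $G_1$ of $Q\cap N$ in $G=\mathrm{Aut}_{\mathcal F}(Q)$ is proper. By maximality and (F1), the image of $G_1$ in $\mathrm{Out}_{\mathcal F}(Q)$ is strongly embedded.

Choose $k$ with $\Omega_k(T')\not\le Q$, and $x\in N_{\Omega_k(T')}(Q)\smallsetminus Q$ with $x^2\in Q$. Fix $g\in G\smallsetminus G_1$, and set
$$B=Q\cap\Omega_k(T'),\qquad B'=g(B),\qquad \xi=c_x,\qquad \xi'=g\xi g^{-1}.$$
The image of $\xi\xi'$ in $\mathrm{Out}_{\mathcal F}(Q)$ has odd order and lies outside that of $G_1$. So $\xi\xi'$ has a power $\theta\notin G_1$ of odd order.

The groups $B$ and $B'$ are abelian and normal in $Q$. Also $\xi$ centralizes $B$ and $Q/B$, while $\xi'$ centralizes $B'$ and $Q/B'$. Set $B''=\{b'\in B'\mid b'^2\in B\}$. If $b\in B$ and $\xi'(b)=bb'$, then $\xi'^2(b)=bb'^2$. Since $\xi'^2$ is inner, this gives $b'\in B''$.

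Thus $\xi$ and $\xi'$ centralize both $Q/BB'$ and $BB'/BB''$. Hence $[Q,\theta]\le BB''$, and $BB''\le Q\cap N$ by (i). So $\theta\in G_1$, a contradiction. ∎

## 2. Roots and reflections

A *root* is a $W$-conjugate of $T^-(y)$ for some toral element $y$ which induces a reflection. Let $\Sigma$ be the set of roots, $T_\Sigma$ their product, and $z_A$ the involution in a root $A$. The group $W$ can be infinite, but the next lemma produces a finite reflection group.

**Lemma 2.1.** *The set $\Sigma$ is finite. For each $A\in\Sigma$, all reflections $s\in W$ with $[T,s]=A$ have the same restriction $s_A$ to $T_\Sigma$. The $s_A$ generate a finite group $W_0$.*

*Proof.* Let $y,y'$ be toral elements inducing distinct reflections which agree on $\Omega_2(T)$. The kernel of $GL(\Lambda)\to GL(\Lambda/4\Lambda)$ is torsion free, so $yy'$ has infinite order. The internal cyclic group $\langle yy'\rangle$ therefore contains a torus $B$ of rank one. By Lemma 1.2(d), $y^2$ and $y'^2$ lie in some $\Omega_k(T)$. So $y$ and $y'$ invert $\langle yy'\rangle$ modulo this finite group, and hence invert $B$. Thus $T^-(y)=B=T^-(y')$.

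It follows that toral elements give only finitely many tori $T^-(y)$, and $S$ permutes these. The index of $\mathrm{Aut}_S(\Omega_k(T))$ in $\mathrm{Aut}_{\mathcal F}(\Omega_k(T))$ is odd, hence at most $|GL(\Lambda/2\Lambda)|$ for all $k$. So $\Sigma$ is finite.

A unipotent element of $W$ has a power which normalizes, and hence centralizes, every root. So it acts trivially on $T_\Sigma$. This applies to the product of two reflections with the same root. Finally, a group generated by a finite normal set of involutions is finite, by Dietzmann's lemma. ∎

Distinct roots $A,B$ are *orthogonal* if $s_A$ and $s_B$ commute; equivalently, if $s_A$ centralizes $B$. The *components* of $\Sigma$ are the connected components under non-orthogonality. A root is *isolated* if it forms a component by itself.

By the classification of 2-adic reflection groups [CE], the reflections in a component generate either an irreducible Weyl group in its usual representation, or the group $G_{24}\cong\{\pm1\}\times GL_3(2)$ of rank three. They are all the reflections of that group, since they form a normal generating set.

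The following proposition is our main tool.

**Proposition 2.2.** *Let $y\notin T$ be toral with $y^2\in T$, and let $e$ be the rank of $T^-(y)$. Choose $X$ maximal such that $T^+(y)\le X\le T$ and $\langle X,y\rangle$ is toral. Then there are elements $x_1,\dots,x_e\in T^-(y)\smallsetminus X$ with $x_i^2\in X$, a morphism $\varphi$ defined on $\langle X,y,x_1,\dots,x_e\rangle$, and $w\in W$ with $w|_X=\varphi|_X$, such that $u=\varphi(y)$ and $r_i=\varphi(x_i)$ satisfy the following.*

- (a) *$u\in T$, and the $r_i$ induce reflections with pairwise orthogonal roots. Their product acts on $T$ as $wc_yw^{-1}$.*
- (b) *$u^2$ and $[u,r_i]$ lie in $w(X)$, and $\langle w(X),r_i\rangle$ is toral.*
- (c) *If $r$ is a nonempty product of distinct $r_i$, then $\langle w(X),u,r\rangle$ is not toral. In particular, $u\notin T^+(r_i)$.*

*Proof.* Such an $X$ exists by Lemma 1.2(b), since $C_T(y)/T^+(y)$ is finite. It contains $y^2$. The quotient $T/X$ is a torus of rank $e$ inverted by $y$.

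Set $N/X=\Omega_1(T/X)$ and $Y=\langle y,X\cap T^-(y)\rangle$. Then $Y$ is finite and toral, and $N$ normalizes $Y$ since $[N,y]\le X\cap T^-(y)$. Choose $\varphi$ defined on $N_S(Y)$ with $\varphi(Y)\le T$. Since $X=T^+(y)(X\cap T^-(y))$, we have $\varphi(X)\le T$. Choose $w$ by Lemma 1.2(c).

If $x\in N$ and $\varphi(x)$ centralizes $T$, then $\varphi(x)\in T$, so $x\in X$ by maximality. Hence $\varphi(N)/\varphi(X)\cong(\mathbb Z/2)^e$ acts faithfully on $T$, and it centralizes the subtorus $w(T^+(y))$ of corank $e$. Upon diagonalizing this action over $\mathbb Q_2$, we see that it is generated by $e$ commuting reflections. Let $x_i\in N\cap T^-(y)$ represent them.

Both $wc_yw^{-1}$ and $r_1\cdots r_e$ centralize $w(T^+(y))$ and invert the quotient. Their product is unipotent, hence trivial on $T_\Sigma$. So both invert each $T^-(r_i)$, and they are equal on $T$. This proves (a).

Point (b) is clear, and the first claim in (c) is the maximality of $X$. The second follows because $\langle w(X),r_i\rangle T^+(r_i)$ is toral. ∎

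**Corollary 2.3.** *Every toral element acts on $T_\Sigma$ as an element of $W_0$. The subgroup $S^\circ$ of elements of $S$ which normalize each component of $\Sigma$ is strongly closed.*

*Proof.* By Proposition 2.2(a), Lemma 1.3 applies with $T'=T$ to $S^\circ$. It also applies, for each $k$, to the group of elements which act on $\Omega_k(T_\Sigma)$ as elements of $W_0$. The first claim follows since $W_0$ is finite. ∎

For a root $A$, let $\ker A$ be the set of $t\in T_\Sigma$ with the following property: there are $w\in W$, and $r\in S$ inducing a reflection with root $w(A)$, such that $\langle w(t),r\rangle$ is toral. Set $T_A^+=(1+s_A)T_\Sigma$. By Lemma 1.2(b), $\ker A$ is a union of cosets of $T_A^+$, and
$$T_A^+\subseteq\ker A\subseteq C_{T_\Sigma}(s_A)=T_A^+\langle z_A\rangle .$$
So $\ker A=C_{T_\Sigma}(s_A)$ if $z_A\in\ker A$, and $\ker A=T_A^+$ otherwise.

We call $A$ *long* if $z_A\in\ker A$, and $z_A\notin\ker B$ for each root $B\neq A$ not orthogonal to $A$.

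**Lemma 2.4.** *If $A$ and $B$ are long, then $s_As_B$ does not have order four. In particular, a component of type $G_{24}$ has no long roots. Every other component of rank at least two contains a long root.*

*Proof.* Let $A,B$ be distinct non-orthogonal roots, spanned by primitive vectors $a,b\in\Lambda$, so that $z_A=a/2$ and $z_B=b/2$. Write $s_B(a)=a-\lambda_{AB}b$ with $\lambda_{AB}\in\mathbb Z_2$. Then $\lambda_{AB}\lambda_{BA}=1,2,3$ according as $s_As_B$ has order $3,4,6$.

If $\lambda_{AB}$ is even, then $s_B$ fixes $z_A$, so $A$ and $B$ are not both long. This proves the first claim. The second follows since the reflections of $G_{24}$ are all conjugate, and two of them have product of order four.

If $\lambda_{AB}$ is a unit, then $s_B(z_A)=z_Az_B$. Hence
$$z_A\notin\ker B\qquad\text{and}\qquad z_B\in T^+_B\subseteq\ker B. \tag{1}$$
So in a component of rank at least two with no products of order four, every root is long.

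In types $\mathsf B_n$ and $\mathsf F_4$ there are two classes of roots. Number them so that $\lambda_{AB}$ is a unit whenever $A$ is in the first class. If $z_A\in\ker A$ for such $A$, then $A$ is long by (1).

Otherwise take $B$ in the second class; then $z_B\in\ker B$ by (1). Let $A$ be in the first class and not orthogonal to $B$. Then $\lambda_{BA}/2$ is a unit, and $b-(\lambda_{BA}/2)a\in\Lambda$ is fixed by $s_A$. So $z_B$ lies in $T_A^+z_A$, which is disjoint from $\ker A$. Roots in the second class are covered by (1). Thus $B$ is long. ∎

## 3. Quaternion and dihedral subgroups

We now attach subgroups of $S$ to long and isolated roots. We start with a lemma on finite systems.

**Lemma 3.1.** *Let $\mathcal E$ be a saturated fusion system over a finite 2-group, and $K$ a dihedral or quaternion subgroup of order at least $16$ with cyclic maximal subgroup $C$. Assume that $\Omega_2(C)\trianglelefteq\mathcal E$ and that $K\smallsetminus C$ is closed under $\mathcal E$-conjugacy. Then $C$ is strongly closed.*

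*Proof.* If a subgroup $Q$ meets $K\smallsetminus C$, then $Q\cap C$ is the set of products of two elements of $Q\cap(K\smallsetminus C)$, and so is $\mathrm{Aut}_{\mathcal E}(Q)$-invariant. By (F1), it suffices to show that each essential subgroup $Q$ meets $K\smallsetminus C$.

Otherwise $C_0=Q\cap K$ is cyclic and contains $\Omega_2(C)$. Since $K$ is normal in the underlying group, there is $x\in N_K(Q)\smallsetminus Q$ with $x^2\in Q$, and $[Q,x]\le C_0$. By (F1), for some $g\in\mathrm{Aut}_{\mathcal E}(Q)$ the product $c_x\cdot gc_xg^{-1}$ has a power $\theta\ne1$ of odd order. Then $[Q,\theta]\le Y=C_0\,g(C_0)$, so $\theta$ acts nontrivially on the metacyclic group $Y$.

A metacyclic 2-group with a nontrivial automorphism of odd order is $Q_8$ or homocyclic of rank two [Sa]. So $|C_Y(\theta)|\le2$. But $\theta$ centralizes $\Omega_2(C)$. ∎

Fix a root $A$ which is long or isolated, and let $\mathcal O$ be its $W$-orbit. For $B\in\mathcal O$, choose $u_B\in B$ of order four if $A$ is long, and of order two otherwise. In both cases,
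$$u_B^2=u_{B'}^2\quad\Longrightarrow\quad B=B'\ \text{ or }\ B,B'\text{ are orthogonal}. \tag{2}$$
Let $\mathcal V$ be the set of $y\sim u_A$ with $y^2\in T$. Let $\mathcal V_B$ consist of the $y\in\mathcal V$ with $y\in B$ or $[T,y]=B$. Set $K_B=\langle\mathcal V_B\rangle$ and $\mathcal O^*=\{B\in\mathcal O\mid\mathcal V_B\not\subseteq T\}$.

**Proposition 3.2.**

- (a) *$\mathcal V$ is the disjoint union of the sets $\mathcal V_B$, which are internal. We have $y^2=u_B^2$ for $y\in\mathcal V_B$, and $\mathcal O^*\ne\emptyset$.*
- (b) *For $B\in\mathcal O^*$, the group $K_B$ is quaternion if $A$ is long and dihedral otherwise. Its cyclic maximal subgroup $C_B$ contains $B$ and centralizes $T_\Sigma$, and $K_B\smallsetminus C_B=\mathcal V_B\smallsetminus T$.*
- (c) *If $A$ is long, $B\ne B'$ lie in $\mathcal O^*$, and $z_B=z_{B'}$, then $[K_B,K_{B'}]=1$.*
- (d) *If $A\in\mathcal O^*$ and $\Omega_2(A)$ is fully normalized, then $C_A$ is strongly closed in $N_{\mathcal F}(\Omega_2(A))$.*
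- (e) *If $\mathcal O=\{A\}$ and $u_A^2\in Z(\mathcal F)$, then $K_A$ is strongly closed.*

*Proof.* **(a)** If $y\in\mathcal V\cap T$, use Lemma 1.2(c). If $y\in\mathcal V\smallsetminus T$, apply Proposition 2.2. Then $u=u_B^{\pm1}$ for some $B\in\mathcal O$. Each root $T^-(r_i)$ has $u^2$ in its kernel, and is not orthogonal to $B$ since $u\notin T^+(r_i)$. So it equals $B$. Hence $e=1$, $T^-(y)=w^{-1}(B)$, and $y^2=w^{-1}(u_B^2)$. Disjointness follows from (2). The sets are internal, since $\mathcal V$ is defined by $y^2\in\Omega_1(T)$ and the $s_B$ are distinguished on some $\Omega_k(T_\Sigma)$.

Next take a toral $y$ inducing a reflection with root $B\in\mathcal O$, with $\langle z_B,y\rangle$ toral if $A$ is long. In Proposition 2.2 we then have $X\cap B=\langle u_B^2\rangle$. So $x_1=u_B^{\pm1}$, and $r_1\in\mathcal V\smallsetminus T$.

**(b)** For $y\in\mathcal V_B\smallsetminus T$, set $Q_y=\langle y,u_B\rangle$, and say that $Q_y$ *lies over* $B$. It is $Q_8$ or a four-group, and it is not toral. Its elements outside $\langle y^2\rangle$ lie in $\mathcal V_B$.

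If $\varphi$ is defined on $Q_y$ and $\varphi(y^2)\in T$, then $\varphi(Q_y)$ is again a group of this form. Indeed, each of $\varphi(y)$, $\varphi(u_B)$, $\varphi(yu_B)$ lies in $T$ or induces a reflection. By determinants, one of them is some $u_{B'}^{\pm1}$. Another lies in some $\mathcal V_{B''}\smallsetminus T$. Finally $B'=B''$, since otherwise (2) and Lemma 1.2(b) would make $Q_y$ toral.

We deduce that
$$y,y'\in\mathcal V_B\smallsetminus T\ \text{ and }\ y'\in N_S(\langle y\rangle)\quad\Longrightarrow\quad y'\in y\langle u_B\rangle. \tag{3}$$
To see this, choose $\varphi$ defined on $N_S(\langle y\rangle)$ with $\varphi(y)\in T$. Both $\varphi(Q_y)$ and $\varphi(Q_{y'})$ contain $\varphi(u_B)$, so they lie over the same root. Hence both meet $T$ in $\langle\varphi(y)\rangle$, and $y\in Q_{y'}$.

Now work in $N_S(B)/\langle u_B^2\rangle$. The image $\mathcal J$ of $\mathcal V_B\smallsetminus T$ is a normal set of involutions inverting the image $\bar B$ of $B$. Choose an internal dihedral subgroup $D$, with cyclic maximal subgroup $C\ge\Omega_3(\bar B)$, maximal subject to $D\smallsetminus C\subseteq\mathcal J$.

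Suppose $\mathcal J\not\subseteq D$. In a subnormal series starting at $D$, the first term which meets $\mathcal J\smallsetminus D$ normalizes $\langle D\cap\mathcal J\rangle=D$. So some $y'\in\mathcal J\smallsetminus D$ normalizes $D$. It acts on $C$ as $c\mapsto c^\epsilon$ with $\epsilon\equiv-1\pmod 4$. Fix $y\in D\smallsetminus C$ and set $c_0=(y'y)^2\in C$, so that $(cy)^{y'}=c^\epsilon c_0y$.

If $c_0\in C^2$, then $y'$ centralizes some $cy$, and $y'\in D$ by (3). If $c_0$ generates $C$, then $\langle y,y'\rangle$ contradicts the maximality of $D$. Hence $\mathcal J=D\smallsetminus C$. This gives (b), since in the long case all elements of $\mathcal V_B$ have square $z_B$.

**(c)** By (2), $K_B$ and $K_{B'}$ normalize each other, and by (a) they meet in $\langle z_B\rangle$. Take $y\in\mathcal V_B\smallsetminus T$ and $y'\in\mathcal V_{B'}\smallsetminus T$; then $Q_{y'}\le N_S(\langle y\rangle)$. Choose $\varphi$ as in the proof of (3). Since $y\notin Q_{y'}$, the group $\varphi(Q_{y'})$ lies over a root different from the one in $\mathcal O$ containing $\varphi(y)$. These roots are orthogonal by (2), so $[y,y']=1$.

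**(d)** A conjugate of an element of $K_A\smallsetminus C_A$ in this normalizer lies in $\mathcal V$, has square $u_A^2$, and inverts $\Omega_2(A)$. By (2), it lies in $K_A\smallsetminus C_A$. Apply Lemma 3.1.

**(e)** Here $\mathcal V=\mathcal V_A$ is closed under conjugacy. So we need only consider a morphism $\varphi$ defined on a subgroup of $C_A$ in which $u_A$ is a square. As $-1$ is not a square in $\mathbb Q_2$, $\varphi(u_A)$ does not induce a reflection, and so equals $u_A^{\pm1}$. By (d), it suffices to show that $\varphi$ normalizes $\Omega_2(A)=\langle v\rangle$.

This is now clear if $A$ is long or $\varphi(v)\in T$. Otherwise apply Proposition 2.2 to $\varphi(v)$. It gives $u\in A$ of order four, $T^-(r_1)=A$, and $z_A=u^2\in\ker A$. Thus $A$ is long after all. ∎

**Lemma 3.3.** *If $A$ is long, then every conjugate of $u_A$ lies in $\mathcal V$.*

*Proof.* Suppose $y\sim u_A$ and $z'=y^2\notin T$. Write $T^\pm=T^\pm(z')$. Then $1\ne T^-\le T_\Sigma$ by Proposition 2.2.

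**Step 1.** Choose a morphism defined on $C_S(z')$ which sends $z'$ into $T$. It sends $y$ into some $\mathcal V_B$, the torus $[T^+,y]$ into $B$, and $z'$ to $z_B$. Since $z'\notin T$, this forces $[T^+,y]=1$. So the eigenvalues of $y$ on $\Lambda$ lie in $\{1,\pm\sqrt{-1}\}$.

On $T^-$ we have $(y-1)^2=-2y$, so $y$ acts nontrivially on $\Omega_1(T^-)$. Choose $x\in\Omega_1(T^-)$ with $g=[y,x]\ne1$. Then $y^x=yg$ commutes with $y$, has square $z'$, and is not in $\langle y\rangle$.

Apply a morphism defined on $C_S(y)$ which sends $y$ into $T$, say into $B_1\in\mathcal O$. It sends $yg$ into $\mathcal V_{B_2}$ for some $B_2\neq B_1$, orthogonal to $B_1$ by (2). By Lemma 1.2(b), $\langle y,yg\rangle$ is toral. So after changing the morphism and the roots, we may assume that $y,yg$ are sent to elements $u_1\in B_1$, $u_2\in B_2$, where $B_1,B_2\in\mathcal O$ are orthogonal and $z_{B_1}=z_{B_2}$.

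Now $u_1u_2\sim z'g\sim z'$, so $u_1u_2=z_{B_3}$ for some $B_3\in\mathcal O$. This element is moved by $s_{B_1}$ and by $s_{B_2}$. So $B_3$ is distinct from, and not orthogonal to, both $B_1$ and $B_2$.

Also $g\sim u_1^{-1}u_2\sim z_{B_3}$. So $g=z_{B_4}$ for some $B_4\in\mathcal O$, and $g$ is moved by a reflection in the component of $B_4$. By Corollary 2.3, $y$ acts as an element of $W_0$. Since $g\in[T_\Sigma,y]$, its projection to the reflection group of that component is nontrivial. In view of the eigenvalues, the components which meet $\mathcal O$ are not of type $\mathsf A_3$ or $\mathsf G_2$.

**Step 2.** By Lemma 2.4, $s_{B_1}s_{B_3}$ and $s_{B_2}s_{B_3}$ now have order three. Let $\Phi$ be the $W_0$-orbit of a primitive vector spanning $B_1$. It is a simply laced root system, normalized so that $(a,a)=2$ for $a\in\Phi$. Choose $a_i\in\Phi$ spanning $B_i$, with $u_1=a_1/4$, $u_2=a_2/4$ and $(a_1,a_3)=-1$. Then
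$$\omega=\tfrac14(a_1+a_2+2a_3)\in\Lambda .$$
Since reflections preserve $\Lambda$, we have $(b,\omega)\in\mathbb Z$ for all $b\in\Phi$. Taking $b=a_3$ gives $(a_2,a_3)=1$, and so $(\omega,\omega)=3/4$.

Thus $\omega$ and the $a_i$ generate the weight lattice of the subsystem $\Phi_0\cong\mathsf A_3$ spanned by the $a_i$. Each $b\in\Phi$ therefore projects into the root lattice of $\Phi_0$, and so lies in $\Phi_0$ or is orthogonal to it. Hence the component has type $\mathsf A_3$ or $\mathsf B_3$, and the first was excluded.

In type $\mathsf B_3$, we have $\Phi=\{\pm\epsilon_i\pm\epsilon_j\}$ and $\omega=\frac12(\pm\epsilon_1\pm\epsilon_2\pm\epsilon_3)$. Let $B$ be the root spanned by $\epsilon_1=\pm(1-s_B)\omega\in\Lambda$. This vector is primitive, since $(\epsilon_1+\epsilon_2,\epsilon_1)=1$. So $z_B=(1+s_B)(\omega/2)\in T_B^+$, and $\ker B=C_{T_\Sigma}(s_B)$. This contains the involution $(\epsilon_1+\epsilon_2)/2$ of a long root not orthogonal to $B$, a contradiction. ∎

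The definition of a quaternion fusion packet is recalled in (F6).

**Proposition 3.4.** *If $A$ is long, then $\Omega=\{K_B\mid B\in\mathcal O^*\}$ makes $(\mathcal F,\Omega)$ a quaternion fusion packet.*

*Proof.* We may assume that $\langle u_A\rangle$ is fully normalized. For each $B\in\mathcal O$, choose a morphism $\psi_B$ defined on $N_S(\langle u_B\rangle)=N_S(B)$ which sends $\langle u_B\rangle$ to $\langle u_A\rangle$, and hence $B$ to $A$.

If $B\in\mathcal O^*$ and $\varphi$ is defined on $K_B$, then $\varphi(K_B)\le K_{\varphi(B)}$. In particular $A\in\mathcal O^*$. The group $C_S(\Omega_2(T_\Sigma))$ contains $C_A$ and is mapped onto itself by $\psi_B$. So $K_A$ lies in the image of $\psi_B$, and $\psi_B^{-1}(K_A)\le K_B$. Thus the members of $\Omega$ have the same order, and $\Omega$ is closed under conjugacy. With Proposition 3.2(a,b), this gives (Q1) and (Q2).

Let $y$ be conjugate to a noncentral element of $K_A$. We claim that there is $B\in\mathcal O$ with $y\in N_S(B)$ and $\psi_B(y)\in K_A$. If $y$ has order four, this follows from Lemma 3.3. Otherwise the elements of order four in $\langle y\rangle$ lie in $\mathcal V$ and are squares, so they are $u_B^{\pm1}$ for some $B$. Then $\psi_B(y)\in C_A$ by Proposition 3.2(d).

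In particular, $y$ acts on $T_\Sigma$ trivially or as $s_B$. Suppose it centralizes $z_{B'}$, where $B'\in\mathcal O^*$. If it acts as $s_B$, then $z_{B'}\in\ker B$, so $B'$ is equal or orthogonal to $B$. In either case $y$ normalizes $B'$, and hence $K_{B'}$. This proves (Q3).

If $z_{B'}\in\langle y\rangle$, then $z_{B'}=z_B$, and $K_{B'}\le N_S(B)$. By Proposition 3.2(c), $\psi_B(K_{B'})$ equals or centralizes $K_A$. This proves (Q4). ∎

## 4. A characterization of the systems $\mathcal F_{\rm Sol}(q)$

In this section all fusion systems are finite. We first recall from [LO, Section 2] the structure of $S\in\mathrm{Syl}_2(\mathrm{Spin}_7(q))$, where $2^{n+1}$ is the 2-part of $q^2-1$.

Let $\widehat Q=\langle c,b\rangle$ be quaternion with $|c|=2^{n+1}$, and set $Q=\langle c^2,b\rangle$. Let $S_U$ be the group of triples $[x_1,x_2,x_3]$ of elements of $\widehat Q$ which are congruent modulo $Q$, taken modulo $(-1,-1,-1)$. Then $S=S_U\langle\tau\rangle$, where the involution $\tau$ exchanges the first two coordinates.

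Let $Q_i=\langle C_i,b_i\rangle$ be the $i$-th copy of $Q$, where $C_i$ is the copy of $\langle c^2\rangle$. Let $u_i\in C_i$ have order four, and set $z_i=u_i^2$ and $z=z_3$. Define
$$U=\langle z_1,z_2\rangle,\qquad H=C_1C_2C_3\langle[c,c,c]\rangle,\qquad E=\Omega_1(H)=U\langle u_1u_2u_3\rangle .$$
Then $S_U=C_S(U)$, $C_S(H)=H$, and $S/H\cong \mathbb Z/2\times D_8$. Also $C_S(E)=H\langle b_1b_2b_3\rangle$, where the involution $b_1b_2b_3$ inverts $H$. By the proof of [LO, Proposition 2.9], $H$ is the only subgroup of $S$ isomorphic to $(\mathbb Z/2^n)^3$.

**Lemma 4.1.** *Let $\mathcal F$ be a saturated fusion system over this group $S$, with one class of involutions. Then $\mathrm{Aut}_{\mathcal F}(H)=\{\pm1\}\times L$, where $L$ is the subgroup of elements of determinant one, and $L$ restricts isomorphically onto $GL(E)$.*

*Proof.* Each involution $x\in E$ is sent to $z$ by a morphism defined on $C_S(x)$, and this normalizes $H$. So the image of $\mathrm{Aut}_{\mathcal F}(H)$ in $GL(E)$ has order divisible by $56$, and equals $GL(E)$. The kernel is a normal 2-subgroup, hence lies in $\mathrm{Aut}_S(H)$ and equals $\{\pm1\}$. The splitting follows since $GL(E)$ is perfect and $\det(-1)\ne1$. ∎

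The next proposition is in essence a case of [A2]. We give a direct proof, which like the correction to [LO] rests on the rigidity of lifts of $GL_3(2)$.

**Proposition 4.2.** *Every saturated fusion system over $S$ which satisfies conditions (a) and (b) of the introduction is isomorphic to $\mathcal F_0=\mathcal F_{\rm Sol}(q)$.*

*Proof.* Let $\mathcal F$ be such a system, and set $\mathcal C=\mathcal F_S(\mathrm{Spin}_7(q))$. For each involution $y\ne z$, there is a $\mathcal C$-morphism $C_S(y)\to S_U$ sending $y$ to $z_1$. By Lemma 4.1 and the extension axiom, an element of $\mathrm{Aut}_{\mathcal F}(S_U)$ sends $z_1$ to $z$. Hence any morphism defined on a centric subgroup can be composed with such morphisms so as to fix $z$. Thus $\mathcal F$ is generated by $\mathcal C$ and $\mathrm{Aut}_{\mathcal F}(S_U)$.

An automorphism of $S_U$ of odd order which centralizes $U$ also centralizes $E$, then $H$, and then $S_U$. So $\mathrm{Out}_{\mathcal F}(S_U)\cong GL(U)\cong\mathrm{Sym}(3)$.

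We claim that $\mathrm{Aut}_{\mathcal F}(H)=\mathrm{Aut}_{\mathcal F_0}(H)$. Lemma 4.1 gives two sections $GL(E)\to\mathrm{Aut}(H)$, and by (a) they agree on the stabilizer of $z$. The module $\mathrm{End}(E)$ is the sum of the trivial and Steinberg modules, so $H^1(GL(E);\mathrm{End}(E))=0$. By induction on $n$, the sections are conjugate in $\mathrm{Aut}(H)$. The conjugating element commutes with the lifted stabilizer of $z$. Only scalars in $\mathrm{End}(E)$ commute with that stabilizer, so by induction the same holds in $\mathrm{End}(H)$. This proves the claim.

Choose $\theta\in\mathrm{Aut}_{\mathcal F}(S_U)$ and $\theta_0\in\mathrm{Aut}_{\mathcal F_0}(S_U)$ which agree on $H$ and act with order three on $U$. Both permute the groups $C_i=[H,b_i]$. They also permute the $Q_i$, since $Q_i$ is generated by the $C_{\mathcal C}(U)$-conjugates of $u_i$. So $\theta\theta_0^{-1}$ centralizes $H$ and sends each $b_i$ into $C_ib_i$. It is therefore a product of powers of the automorphisms $\delta_i$ given by conjugation by $c$ in the $i$-th coordinate.

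The $\delta_i$ generate a four-group $V\le\mathrm{Out}(S_U)$, and $V\cdot\mathrm{Out}_{\mathcal F_0}(S_U)\cong\mathrm{Sym}(4)$ contains $\mathrm{Out}_{\mathcal F}(S_U)$. Exactly two subgroups of order six in this group contain $c_\tau$, and $\delta_3$ exchanges them. The Frobenius automorphism multiplies $[1,1,c]\in\mathrm{Spin}_7(\overline{\mathbb F}_q)$ by $z$. So this element normalizes $\mathrm{Spin}_7(q)$, as well as $S$. Thus either $\mathcal F=\mathcal F_0$, or conjugation by $[1,1,c]$ carries $\mathcal F$ to $\mathcal F_0$. ∎

In the following criterion, $S$ is no longer assumed to be known.

**Proposition 4.3.** *Let $\mathcal F$ be a saturated fusion system over a finite 2-group $S$, with one class of involutions. Let $M$ be a finite group with Sylow subgroup $S$ and $\mathcal F_S(M)\subseteq\mathcal F$. Assume the following.*

- (i) *There is an $\mathrm{Aut}_{\mathcal F}(S)$-invariant subgroup $H\cong(\mathbb Z/2^n)^3$, with $n\ge3$, which is normal in $M$. The quotient $M/H\cong \mathbb Z/2\times GL_3(2)$ acts faithfully on $H$.*
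- (ii) *Let $\langle z\rangle<U<E=\Omega_1(H)$ be the $S$-invariant flag. There are quaternion subgroups $K_1,K_2,K_3$ of order $2^{n+1}$, strongly closed in $C_{\mathcal F}(U)$ and permuted transitively by $N_M(U)$, whose involutions $z_1,z_2,z_3=z$ are those of $U$.*
- (iii) *$C_i=K_i\cap H$ has order $2^n$, and the elements of order four in $K_i$ are conjugate in $C_{\mathcal F}(U)$.*

*Then $\mathcal F\cong\mathcal F_{\rm Sol}(q)$ for some $q$ such that $2^{n+1}$ is the 2-part of $q^2-1$.*

*Proof.* The $K_i$ are normal in $C_S(U)$ and intersect trivially, so they commute. Choose $b_i\in K_i\smallsetminus C_i$ and $u_i\in C_i$ of order four.

The group $[H,b_i]$ is nontrivial and cyclic, so it is not normal in $M$. Thus $b_i$ is not central modulo $H$, and it acts nontrivially on $E\cong H/H^2$. It follows that $[H,b_i]=C_i$, that $C_H(b_i)=C_jC_k$ for $\{i,j,k\}=\{1,2,3\}$, and that $b_i$ induces the transvection of $E$ with centre $z_i$ and axis $U$.

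The product $b_1b_2b_3$ represents the central involution of $M/H$. So the $b_i$ lie outside the factor $GL_3(2)$, and $C_S(U)=HK_1K_2K_3$. The other two transvections with centre $z$ are induced by $C_M(z)$-conjugates $b_4,b_5\in S$ of $b_3$. We have $b_4b_5\in Hb_1b_2$ and $S=C_S(U)\langle b_4\rangle$.

**Step 1: $\mathcal C=C_{\mathcal F}(z)$ is quasisimple.** Let $N\not\le\langle z\rangle$ be strongly closed in $\mathcal C$. Since $|[H,x]|>2$ for $x\in S\smallsetminus H$, we have $N\cap H\not\le\langle z\rangle$. This group is $C_M(z)$-invariant, so it is not contained in $U=C_H(K_1K_2K_3)$. Hence it is not centralized by some $b_i$. As $H/C_jC_k$ is cyclic, $N$ contains an element of $u_iC_jC_k$.

There is a morphism in $C_{\mathcal F}(U)$, defined on $\langle b_i\rangle K_jK_k$, which sends $b_i$ to $u_i$. It normalizes $C_j$ and $C_k$. So $N$ meets $b_iC_jC_k$, and therefore contains $[H,b_i]=C_i$ and then $K_i$.

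If $i=3$, then $N\ge[H,b_4b_5]\ni u_1$, so $K_1\le N$. So in all cases $N$ contains $C_1$ and its $C_M(z)$-conjugates, which generate $H$. Then $N$ contains every $K_j$ and $b_4$, so $N=S$.

An element of odd order in $\mathrm{Aut}_{\mathcal F}(S)$ stabilizes the flag in $E$, so it centralizes $H$ and is trivial. It follows that $\mathcal C/\langle z\rangle$ is simple and that $O^2(\mathcal C)=\mathcal C$.

**Step 2: $(\mathcal C,\{K_1,K_2\})$ is a quaternion fusion packet.** Let $\varphi\in\mathrm{Hom}_{\mathcal C}(K_1,S)$. Then $\varphi(z_1)$ is a fourth power, so it lies in $E\smallsetminus\langle z\rangle$. After composing with conjugation by an element of $C_M(z)$, we obtain a morphism in $C_{\mathcal F}(U)$. So $\varphi(K_1)$ is $C_M(z)$-conjugate to $K_1$.

A transvection in $\mathrm{Aut}_S(E)$ whose centre is not $z$ has axis $U$. Hence $\varphi(K_1)$ is $K_1$ or $K_2$. Conditions (Q1)–(Q4) are now immediate from (ii).

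**Step 3.** By (F6), $\mathcal C$ is the fusion system of a quasisimple group $G$ of Lie type in odd characteristic, and $z\in Z(G)$ by the $Z^*$-theorem. So $G$ is a quotient of $SL^\pm_{2m}(q)$, $Sp_{2m}(q)$, a spin group, or the simply connected group $E_7(q)$.

The sectional rank of $S$ is six: it is at most six by (i), and $K_1K_2K_3/U$ is a product of three dihedral groups. So $G$ has no section $PSL_2(q)^4$. Also $G$ is not a quotient of $SL_2(q)$, $Sp_4(q)$ or $SL_4^\pm(q)$, whose sectional 2-ranks are at most five. This leaves $SL_6^\pm(q)$, $Sp_6(q)$, $\mathrm{Spin}_8^-(q)$ and $\mathrm{Spin}_7(q)$, up to centres of odd order.

The first two are excluded since $|Z(S)|=2$. A Sylow subgroup of the third has order $2^k$ with $k\equiv2\pmod 3$, whereas $|S|=2^{3n+4}$. So $G=\mathrm{Spin}_7(q)$, and Proposition 4.2 applies. ∎

*Proof of Theorem B.* We return to the notation at the start of the section. Let $\mathcal F$ be a saturated system over $S$ with one class of involutions.

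Suppose first that $n=2$. The group $S$ is generated by involutions, so it has no proper nontrivial strongly closed subgroup. As in Step 1 above, $\mathrm{Aut}_{\mathcal F}(S)$ is a 2-group, so $\mathcal F$ is simple. By [BGLB, Theorem 4.1], the only simple systems over $S$ are $\mathcal F_{\rm Sol}(3)$ and that of $Co_3$, and the latter has two classes of involutions.

Now let $n\ge3$. Set $\mathcal K=C_{\mathcal F}(U)$, and let $M$ be a model for $N_{\mathcal F}(H)$, as in (F3). Lemma 4.1 gives condition (i) of Proposition 4.3. It remains to construct the $K_i$.

An element of $S_U$ with square $z_i$ either lies in $Q_iU$, or has the form $x_jx_k$ with $x_j\in Q_j$ and $x_k\in Q_k$ of order four. Elements of different kinds commute. Hence:

> (∗) A quaternion subgroup of $S_U$ with involution $z_i$ either lies in $Q_iU$ and does not centralize $u_i$, or lies in $Q_jQ_k$ and centralizes neither $u_j$ nor $u_k$.

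The involution $y=b_1u_2u_3$ is sent to $z$ by a morphism defined on $C_S(y)$. This sends $U$ into $E$, because $U$ consists of fourth powers in $C_2C_3$. So it sends $\langle U,y\rangle$ onto $E$, and it sends $b_1$ to an element of order four in $C_S(E)$, which must lie in $H$. By Lemma 4.1, $b_1$ is $\mathcal K$-conjugate to an element of $H$.

Since $H$ is abelian and weakly closed, the fully centralized $\mathcal K$-conjugates of $b_1$ also lie in $H$. So there is a $\mathcal K$-morphism $\varphi$ defined on $\langle b_1\rangle Q_2Q_3$ with
$$\varphi(b_1)\in u_1E=u_1U\cup u_2u_3U.$$
By (∗), $\varphi(Q_2)$ does not centralize $u_2u_3$. Hence $\varphi(b_1)=u_1x$ for some $x\in U$. By (∗) again, $\varphi(Q_j)\le Q_jU$ for $j=2,3$. Then $\varphi(u_j)=u_j^{\pm1}$, since $u_j$ is a square in $Q_j$.

The same argument applies to $b_2$ and $b_3$, and the elements of $C_ib_i$ are all $H$-conjugate. Applying it twice shows that each element $x_2x_3$ of the second kind is $\mathcal K$-conjugate into $u_2u_3U$.

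Now $\mathcal K$-fusion in $H$ is controlled by $\mathrm{Aut}_{\mathcal K}(H)=\mathrm{Aut}_{S_U}(H)$. So the only $\mathcal K$-conjugates of $u_1$ in $H$ are $u_1^{\pm1}$. It follows that the $\mathcal K$-class of $u_1$ is exactly the set of elements of order four in the quaternion group $K_1=\langle C_1,b_1x\rangle$. The only squares of elements of $S_U$ in this class are $u_1^{\pm1}$. So Lemma 3.1, applied to $N_{\mathcal K}(\langle u_1\rangle)$, shows that $K_1$ is strongly closed in $\mathcal K$.

Define $K_2,K_3$ in the same way. The group $N_M(U)$ permutes the $C_i$ transitively, and hence also the $K_i$. Proposition 4.3 now gives $\mathcal F\cong\mathcal F_{\rm Sol}(q')$, where $q'^2-1$ and $q^2-1$ have the same 2-part. For such $q'$, $\mathcal F_{\rm Sol}(q')\cong\mathcal F_{\rm Sol}(q)$ by [COS, Theorem 3.4]. ∎

## 5. Simple systems without long roots

Until the proof of Theorem A at the end of this section, $\mathcal F$ is a simple limit system over an infinite group $S$, with no long roots. By Lemma 2.4, each component of $\Sigma$ either has type $G_{24}$, or is a single root $A$ with $z_A\notin\ker A$.

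**Lemma 5.1.** *Each component of $\Sigma$ is $W$-invariant.*

*Proof.* Let $T_1,\dots,T_m$ be the tori generated by the components in one $W$-orbit. Their product is direct: in one case $G_{24}$ has no nontrivial fixed points on $T_i$, and in the other $z_A\notin T_A^+$. The involutions in the $T_i$ all lie in one $\mathcal F$-class $\mathcal I$.

Let $y\in\mathcal I\smallsetminus T$, and apply Proposition 2.2. Then $u$ lies in some $T_j$, and by part (c) so do all the roots $T^-(r_k)$. Hence $T^-(y)\le T_i=w^{-1}(T_j)$. Moreover, $yt\sim u\,w(t)$ for all $t\in T^+(y)$. So $\mathcal I$ is partitioned into the internal sets
$$\mathcal I_i=\{y\in\mathcal I\mid y\in T_i\ \text{ or }\ 1\ne[T,y]\le T_i\}.$$

Choose an involution $t_i\in T_i\cap Z(S^\circ)$ for each $i$. We claim that
$$yt_i\in\mathcal I\cup\{1\}\ \text{ for }y\in\mathcal I_i,\qquad yy'\notin\mathcal I\cup\{1\}\ \text{ for }y\in\mathcal I_i,\ y'\in\mathcal I_j,\ i\ne j. \tag{4}$$
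Both statements are clear for elements of $T$. If $y\notin T$, then $t_i\in tT^-(y)$ for some $t\in\Omega_1(T_i)\cap T^+(y)$, and $yt_i\sim u\,w(t)\in\mathcal I$. If $y\notin T$ and $y'\in T$, then $yy'\sim u\,w(y')\notin\mathcal I$. If $y,y'\notin T$, then $yy'$ acts nontrivially on both $T_i$ and $T_j$. This proves (4).

Let $P$ be centric and radical. Then $N_{Z(S^\circ)}(P)$ centralizes $P\cap S^\circ$ and $P/(P\cap S^\circ)$. By Corollary 2.3, it therefore induces elements of $O_2(\mathrm{Aut}_{\mathcal F}(P))=\mathrm{Inn}(P)$. Hence $Z(S^\circ)\le P$.

Let $\Delta$ be the set of centric subgroups all of whose conjugates contain $t_1,\dots,t_m$. It contains the centric radical subgroups. By (4), each morphism defined on a member $P$ of $\Delta$ sends every $P\cap\mathcal I_i$ into a single set $\mathcal I_{\sigma(i)}$, where $\sigma$ is a permutation. This assignment respects composition and restriction, and is trivial on conjugation by elements of $S^\circ$. By (F5), it is trivial. So each $\mathcal I_i$ is closed under conjugacy, and $m=1$. ∎

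**Lemma 5.2.** *If some root $A$ is isolated, then almost every factor of $\mathcal F$ is the 2-fusion system of a group $PSL_2(q)$ with $q$ odd.*

*Proof.* By Lemma 5.1 and Proposition 3.2, $K=K_A$ is a strongly closed dihedral subgroup whose involutions are all conjugate. Let $V=\langle y,z_A\rangle\le K$ be a four-group, and choose $\varphi$ defined on $C_S(y)$ with $\varphi(y)=z_A$. Then $\mathrm{Aut}_K(V)$ and $\varphi^{-1}\mathrm{Aut}_K(\varphi(V))\varphi$ are distinct subgroups of order two. So $\mathrm{Aut}_{\mathcal F}(V)=\mathrm{Aut}(V)$.

These groups and $\mathrm{Inn}(K)$ generate a subsystem $\mathcal E$ over $K$ which, in almost every factor, is the fusion system of some $PSL_2(q)$. It is invariant under $\mathrm{Aut}(K)$. Also $\mathrm{Aut}_{\mathcal E}(P)\trianglelefteq\mathrm{Aut}(P)$ for all $P\le K$: when $P<K$ is nonabelian, $\mathrm{Aut}_{\mathcal E}(P)$ consists of all automorphisms acting as $\pm1$ on its cyclic maximal subgroup, and the other cases are clear. By (F4), $\mathcal F=\mathcal E$. ∎

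**Proposition 5.3.** *If some component has type $G_{24}$, then almost every factor of $\mathcal F$ is one of the systems $\mathcal F_{\rm Sol}(q)$.*

*Proof.* Let $\Sigma_1$ be this component and $T_1$ its torus, and set $E=\Omega_1(T_1)$. All three are $W$-invariant.

The group $G_{24}$ has $21$ reflections, is generated by three of them, and induces $GL(E)$. For $A\in\Sigma_1$, $s_A$ induces a transvection on $E$, with centre $z_A$ and axis $U_A$. This identifies $\Sigma_1$ with the set of flags in $E$. Roots with the same axis are orthogonal. Since $T_A^+$ contains a subtorus of $T_1$ of rank two, we have $z_A\in U_A\le T_A^+$.

Let $U<E$ be the $S$-invariant four-group, and let $A_1,A_2,A_3$ be the roots with axis $U$. Set
$$S_U=C_S(U),\qquad \mathcal K=C_{\mathcal F}(U),\qquad P=C_S(E),\qquad\mathcal N=N_{\mathcal F}(E).$$
Every morphism defined on $T_1$ lies in $\mathcal N$. So $P$ is weakly closed and centric. Let $M$ be an internal model for $N_{\mathcal F}(P)$, as in (F3). It induces $GL(E)$ on $E$.

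**Step 1: three quaternion subgroups.** Let $r$ be a toral element inducing a reflection with root $A\in\Sigma_1$. Then $\langle U_A,r\rangle$ is toral. For each $i$, an isomorphism $U_A\to U$ sending $z_A$ to $z_{A_i}$ extends to $C_S(U_A)$. The image of $r$ has root $A_i$, and is toral in $\mathcal K$ by Lemma 1.2(c).

So each $A_i$ is a root of the limit system $\mathcal K$. It is isolated and long there, and invariant under the Weyl group of $\mathcal K$. Proposition 3.2 gives quaternion subgroups $K_i\ge A_i$ which are strongly closed in $\mathcal K$. They commute, and $N_M(S_U)$ permutes them transitively.

Let $C_i=K_i\cap P$ be the cyclic maximal subgroup, of (infinite) internal order $2^n$. Choose $b_i\in K_i\smallsetminus C_i$. Then $[P,b_i]\le C_i$.

**Step 2: the groups $H$ and $M_0$.** The group $N_M(U)=C_M(U)N_M(S_U)$ permutes the $C_i$ as it permutes the $A_i$. So the $M$-conjugates of $C_1$ are cyclic groups $C_A\trianglelefteq P$ indexed by $\Sigma_1$. If $b$ is an $M$-conjugate of $b_1$ with root $A$, then $[P,b]\le C_A$.

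Choose three roots $A,A',A''$ whose reflections generate $G_{24}$. Their involutions form a basis of $E$, so
$$H=C_A\times C_{A'}\times C_{A''}\cong(\mathbb Z/2^n)^3.$$
This group is normalized by the corresponding conjugates of $b_1$, which generate a group transitive on $\Sigma_1$. So $H$ contains every $C_B$, and $H\trianglelefteq M$.

Let $M_0$ be the normal closure of $K_1$ in $M$. It contains $H$ and centralizes $P/H$. An element of odd order in $C_{M_0}(E)$ centralizes $H$ and $P/H$, and so is trivial. Thus $C_{M_0}(E)\le P$, and $M_0/H$ is a central extension of $GL(E)$ by a 2-group $Z$. Since $b_1$ and $b_2$ commute, its commutator subgroup $L$ is $GL_3(2)$ and not $SL_2(7)$. So $M_0/H=Z\times L$.

The group $C_M(E)$ conjugates $b_1$ into $b_1P\cap K_1=b_1C_1$, and $M=M_0C_M(E)$. So the images in $M_0/H$ of all $M$-conjugates of $b_1$ lie in one coset of $L$, and $|Z|\le2$. As $b_1b_2b_3$ inverts $T_1$, we conclude that $M_0/H\cong G_{24}$, acting faithfully on $T_1$.

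Set $S_1=S\cap M_0$. Then $S=S_1P$, and $S_1$ is generated by $H$ and conjugates of $b_1$.

**Step 3: $S_1$ is strongly closed in $\mathcal N$.** The group $C_1=K_1\cap P$ is strongly closed in $C_{\mathcal F}(E)$, and hence so is each $C_A$. An $\mathcal N$-morphism between subgroups of $P$ is the composite of a morphism in $C_{\mathcal F}(E)$ and conjugation in $M$. So $H\trianglelefteq\mathcal N$ by (F2).

Let $Q$ be $S$ or an essential subgroup of $\mathcal N$, so that $H\le Q$. We show that each $\alpha\in\mathrm{Aut}_{\mathcal N}(Q)$ normalizes $Q\cap S_1$. If $P\le Q$, then $\alpha$ is induced by $M$, and this is clear.

If $S_1\le Q$, then $Q$ induces a self-normalizing Sylow subgroup of $GL(E)$. So we may assume that $\alpha$ centralizes $E$. Let $b\in S_1$ be a conjugate of $b_1$; then $\alpha(b)\in bP$. Conjugating $P\langle b\rangle$ to $P\langle b_1\rangle$ in $M$, and using the strong closure of $K_1$, we find that $\alpha(b)\in bH$. So $\alpha(S_1)=S_1$.

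Otherwise, $N_P(Q)$ and $N_{S_1}(Q)$ both induce involutions in $\mathrm{Out}_{\mathcal N}(Q)$, and these are conjugate by (F1). One of the first kind centralizes $Q/(Q\cap P)$ and each $\Omega_{k+1}(H)/\Omega_k(H)$. One of the second kind centralizes $(Q\cap P)/H$. So they centralize every $\mathrm{Aut}_{\mathcal N}(Q)$-chief factor of $Q$. This contradicts $O_2(\mathrm{Out}_{\mathcal N}(Q))=1$.

**Step 4: two statements about toral elements.** The first is:

> (∗∗) If $y\in S_1$ has finite order and acts on $T_1$ as an involution of determinant one, then $\langle C_E(y),y\rangle$ is toral.

After conjugating in $M$, we have $y=hb_1b_2$ with $h\in H$, and $C_E(y)=U$. The cyclic group $H/C_1C_2$ is centralized by $b_1b_2$, and its torsion subgroup is the image of $A_3$. Since $y^2\equiv h^2$ modulo $C_1C_2$, we can write $y=y_1y_2t$, with $y_i\in K_i$ of order four and $t\in A_3$.

Apply a $\mathcal K$-morphism defined on $C_{S_U}(y_1)$ which sends $y_1$ into $A_1$. It sends $y_2$ to some $y_2'\in K_2$, and $\langle U,y\rangle$ into $\langle y_2'\rangle A_1A_3$. This group is toral by Lemma 1.2(b), which proves (∗∗).

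The second statement is:

> (∗∗∗) If $y$ is conjugate to an element of $T_1$, and $\langle U',y\rangle$ is toral for some four-group $U'<E$, then $y\in S_1$.

After conjugating in $M$, we may assume $U'=U$. Then $y$ is $\mathcal K$-conjugate to an element of $T_1\le K_1K_2K_3$. This product is strongly closed in $\mathcal K$ by (F2), and lies in $M_0$.

**Step 5: $S_1$ is strongly closed in $\mathcal F$.** We apply Lemma 1.3 with $T'=T_1$; only condition (i) remains. Let $y\notin T$ be conjugate to an element of $T_1$, with $y^2\in T_1$. Use the notation of Proposition 2.2. Then $u\in T_1$, and by part (c), each root $B_i=T^-(r_i)$ lies in $\Sigma_1$. In particular $T^-(y)\le T_1$.

If $e=1$, then $T^+(y)$ contains a four-subgroup of $E$, and $y\in S_1$ by (∗∗∗). For general $e$, this case shows that each $r_i$ lies in $S_1$.

Let $e\ge2$. Since $C_T(r_i)=T^+(r_i)$, the commutator $[u,r_i]\in B_i\cap w(X)$ is nontrivial. It is centralized by $r_i$, so it equals $z_{B_i}$.

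If $z_{B_1}=z_{B_2}$, then $r=r_1r_2$ centralizes $u$ and $w(X)$. So
$$\langle w(X),u,r\rangle\le\langle C_E(r),r\rangle\,T^+(r),$$
which is toral by (∗∗). This contradicts Proposition 2.2(c). Hence $X$ contains the four-group $w^{-1}\langle z_{B_1},z_{B_2}\rangle$, and $y\in S_1$ by (∗∗∗).

**Step 6: $S=S_1$.** Since $[P,M_0]\le H$, the actions of $P$ and $M_0$ on $H$ commute. By Nakayama's lemma, $\mathrm{Aut}_{M_0}(H)$ spans $\mathrm{End}(H)$. So $P$ acts on $H$ by scalars, and $b_1b_2b_3$ acts as $-1$.

Set $N=S_1C_S(H)$. Then $S/N$ embeds in the cyclic group $(\mathbb Z/2^n)^\times/\{\pm1\}$. By (F2), $N$ is strongly closed in $\mathcal N$, and hence in $\mathcal F$ by Lemma 1.3. For each $Q\le S$, elements of odd order in $\mathrm{Aut}_{\mathcal F}(Q)$ centralize the cyclic group $Q/(Q\cap N)$. So $N$ contains the hyperfocal subgroup, and $N=S$ by simplicity.

The group $M_0$ is generated by $H$ and three conjugates of $b_1$. An element of $C_S(H)$ sends each such conjugate $b$, with root $B$, into $bC_B$. So $C_S(H)$ induces at most $2^{3n}$ automorphisms of $M_0$. Since $C_H(M_0)=1$, all of them are induced by $H$. Hence $S=S_1C_S(S_1)$.

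It follows that $\mathrm{Aut}_S(Q)=\mathrm{Aut}_{S_1}(Q)$ for all $Q\le S_1$. So a fully $\mathcal F$-normalized subgroup of $S_1$ is fully automized and receptive in the full subcategory of $\mathcal F$ on the subgroups of $S_1$. This subcategory is therefore saturated, and $S=S_1$ by (F4).

**Step 7.** In a simple system, every involution is conjugate into any given subgroup of index two, by Thompson's transfer lemma [Ly]. So each involution is conjugate to one of determinant one on $T_1$. Such an involution either lies in $E$ or is toral by (∗∗). Since $S=S_1$, we have $T=T_1$, and so all involutions are conjugate.

Proposition 4.3 now applies in almost every factor, with $M_0$, $H$ and the $K_i$. ∎

*Proof of Theorem A.* Suppose the theorem fails for some $\ell$. Let $\mathcal F$ be the ultraproduct of a sequence of counterexamples whose orders tend to infinity. It is a simple limit system over an infinite group.

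By Lemma 1.1, $\Omega_1(T)\ne1$. This subgroup is not normal in $\mathcal F$, so by (F2) it is not strongly closed. Thus there is a toral involution outside $T$, and $\Sigma\ne\emptyset$ by Proposition 2.2.

If some root is long, then by Proposition 3.4 and (F6), almost every factor is the fusion system of a simple group of Lie type in odd characteristic. If no root is long, then Lemma 5.2 or Proposition 5.3 applies. Each case contradicts the choice of the sequence. ∎

## Appendix: Results quoted about fusion systems

Here $\mathcal F$ is a saturated fusion system over a finite 2-group $S$.

**(F1)** [AKO, I.2.6, I.3.3, I.3.5] If $P'$ is a fully normalized conjugate of $P$, then some morphism defined on $N_S(P)$ sends $P$ to $P'$. Every morphism is a composite of restrictions of automorphisms of $S$ and of essential subgroups.

An essential subgroup $Q$ is centric and radical. A proper subgroup of $\mathrm{Aut}_{\mathcal F}(Q)$ which contains all automorphisms that extend to larger subgroups has strongly embedded image in $\mathrm{Out}_{\mathcal F}(Q)$, and such proper subgroups exist. In a group with a strongly embedded subgroup, all involutions are conjugate, and the product of an involution inside that subgroup with one outside it has odd order.

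**(F2)** [AKO, I.4.5, I.4.7], [Cr1] A strongly closed abelian subgroup is normal in $\mathcal F$. A normal subgroup of $\mathcal F$ lies in every essential subgroup. By a theorem of Aschbacher, a product of strongly closed subgroups is strongly closed.

**(F3)** [AKO, III.5.10] If $P$ is centric and weakly closed, then $N_{\mathcal F}(P)=\mathcal F_S(M)$ for a finite group $M$ with Sylow subgroup $S$, $P\trianglelefteq M$ and $C_M(P)\le P$. Such an $M$ is called a *model*.

**(F4)** [AKO, I.6.4], [Cr2] Let $\mathcal E$ be a saturated subsystem over a strongly closed subgroup $K\ne1$. Assume that $\mathcal E$ is invariant under $\mathrm{Aut}_{\mathcal F}(K)$, and that $\mathrm{Aut}_{\mathcal E}(P)\trianglelefteq\mathrm{Aut}_{\mathcal F}(P)$ for all $P\le K$. Then $\mathcal E$ is weakly normal, and $O^{2'}(\mathcal E)$ is normal. In particular, $\mathcal E=\mathcal F$ if $\mathcal F$ is simple.

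**(F5)** Let $\Delta$ be a set of centric subgroups which is closed under conjugacy and overgroups and contains the centric radical subgroups. Suppose that each morphism between members of $\Delta$ is assigned an element of a fixed group, compatibly with composition and trivially on inclusions. If $\mathcal F$ is simple, and conjugation by some $1\ne s\in S$ is assigned the identity, then the assignment is trivial.

Indeed, it defines a homomorphism on the proper locality with object set $\Delta$, whose kernel is a nontrivial partial normal subgroup. By [CH, Theorem A], partial normal subgroups correspond bijectively to normal subsystems.

**(F6)** A *quaternion fusion packet* is a pair $(\mathcal F,\Omega)$, where $\Omega$ is a nonempty set of subgroups of $S$, closed under $\mathcal F$-conjugacy, such that the following hold for all $K,J\in\Omega$.

- (Q1) The members of $\Omega$ are quaternion groups of the same order. Write $z(K)$ for the involution in $K$.
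- (Q2) If $K\ne J$, then $|K\cap J|\le2$.
- (Q3) If $v\in J\smallsetminus Z(J)$, then each conjugate of $v$ which centralizes $z(K)$ normalizes $K$.
- (Q4) If $z=z(K)=z(J)$, $v\in K$, and $\varphi\in\mathrm{Hom}_{C_{\mathcal F}(z)}(\langle v\rangle,S)$, then $\varphi(v)$ lies in $J$ or centralizes $J$.

We use the following case of the main theorem of [A1]. *If $(\mathcal F,\Omega)$ is a quaternion fusion packet, $\mathcal F$ is quasisimple, and the members of $\Omega$ have order at least $16$, then $\mathcal F$ is the 2-fusion system of a quasisimple group of Lie type in odd characteristic.*
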